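\documentclass[12pt]{article}
\usepackage[leqno]{amsmath}
\usepackage{amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}
\newcommand{\TF}{{\mathsf{TF}}}
\newcommand{\D}{\mathsf{D}}
\newcommand{\E}{\mathsf{E}}
\newcommand{\F}{\mathsf{F}}
\newcommand{\x}{\mathsf{x}}
\newcommand{\sn}{\mathsf{n}}
\newcommand{\sm}{\mathsf{m}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Spec}{Spec}
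\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{The ionization conjecture for atoms and molecules\\ in the self-generated magnetic field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Problem}\label{s1}

Ivrii's paper \cite{I1} closes with a list of open questions about atoms and molecules in the self-generated magnetic field. The first two ask for the energy of positive ions, and for upper bounds on the excess negative charge and the ionization energy. We answer them with estimates that are uniform in the charges and positions of the nuclei. This proves the ionization conjecture for this model, for any fixed number of nuclei.

The Hamiltonian is
\begin{gather}
\mathsf H_A=\sum_{1\le j\le N}(T_A-V)_{x_j}+\sum_{1\le j<k\le N}|x_j-x_k|^{-1}
\qquad\text{in }\textstyle\bigwedge^N L^2(\bR^3,\mathbb C^2),\\
T_A=\bigl((i\nabla-A)\cdot\boldsymbol\sigma\bigr)^2,\qquad
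V(x)=\sum_{1\le m\le M}\frac{Z_m}{|x-\x_m|}.
\end{gather}
The points $\x_m$ are distinct, $Z_m>0$, and $Z=Z_1+\dots+Z_M\ge1$. The vector potential lies in $\dot H^1$, that is, $A\in L^6$ and $\partial A\in L^2$. The form domain of $\mathsf H_A$ is $H^1$. Put
\begin{equation}
\E^*_N=\inf_A\Bigl(\inf\Spec\mathsf H_A+\frac1\alpha\int|\nabla\times A|^2\,dx\Bigr),
\qquad \E^*_\infty=\inf_{N\ge0}\E^*_N .
\end{equation}
Since an electron can be sent to infinity, $\E^*_N$ is non-increasing in $N$.

Let $\kappa_c$ be the stability threshold of the non-interacting Coulomb problem. It is the supremum of all $\kappa>0$ with
\begin{equation}\label{kc}
\inf_A\Bigl(\Tr^-\bigl(T_A-|x|^{-1}+1\bigr)+\frac1\kappa\int|\nabla\times A|^2\,dx\Bigr)>-\infty ,
\end{equation}
where $\Tr^-$ is the sum of the negative eigenvalues. This number is positive \cite[Lemma 2.5]{EFS3}, and it is finite because of zero modes \cite{FLL,LY}. Our assumption on the coupling is
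\begin{equation}\label{coupling}
0<\alpha Z\le\kappa<\kappa_c .
\end{equation}
Throughout, positive constants $C$ and $c$ depend only on $M$ and $\kappa$ unless we indicate otherwise. Let $\cE^\TF_N$ be the minimum of the Thomas--Fermi functional over densities of mass at most $N$.

\begin{theorem}\label{main}
Assume \eqref{coupling}. Then for all charges and positions of the nuclei
\begin{align}
&\E^*_N=\E^*_\infty &&\text{if }N\ge Z+C,\label{excess}\\
&\bigl|\E^*_N-\E^*_\infty-(\cE^\TF_N-\cE^\TF_Z)\bigr|\le C\bigl(1+(Z-N)_+\bigr)^{20/9}&&\text{if }N\ge Z/2.\label{ions}
\end{align}
\end{theorem}

Thus binding, in the sense that $\E^*_N<\E^*_{N-1}$, is possible only when $N-Z$ is bounded above. We also obtain the magnetic version of Solovej's generalized ionization conjecture for atoms \cite{S2}.

\begin{corollary}\label{cor}
Assume \eqref{coupling}.

\textup{(i)} The ionization energy satisfies $\E^*_{N-1}-\E^*_N\le C$ for all $N\ge Z$.

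\textup{(ii)} Let $M=1$ and let $Z$ be an integer. Then $n^{-7/3}(\E^*_{Z-n}-\E^*_Z)$ tends to the Thomas--Fermi constant $\lim_{Z\to\infty}(\cE^\TF_{Z-1}-\cE^\TF_Z)$ as $n\to\infty$ and $Z/n\to\infty$.

\textup{(iii)} Let $M=1$, $\x_1=0$, $N=Z$, and let $(\Psi,A)$ have total energy at most $\E^*_Z+1$. Let $\rho$ be the density of $\Psi$ and $\rho^\TF$ the neutral Thomas--Fermi density. Then for $Z^{-1/3}\le r\le1$
\[
\Bigl|\int_{|x|>r}(\rho-\rho^\TF)\Bigr|\le Cr^{-8/3},\qquad
\int_{|x|>r}|\nabla\times A|^2\le C\alpha Zr^{-3}.
\]
\end{corollary}

Since $\int_{|x|>r}\rho^\TF\asymp r^{-3}$, part (iii) determines asymptotically the radius outside which $n\gg1$ electrons remain.

\begin{remark}
The leading term of $\E^*_Z$ was found in \cite{ES} and the Scott term in \cite{EFS3}. Remainder estimates were given in \cite{I1,I3}. For small $\alpha Z$, Ivrii \cite{I3} also bounded the excess charge and the ionization energy by positive powers of $Z$, essentially $Z^{5/7}$ and $Z^{20/21}$. His argument follows the non-magnetic works \cite{FS,SSS}. Estimate \eqref{ions} is intended for $Z-N\ll Z$; it does not compete with \cite{I3} for strongly ionized systems.

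Without a magnetic field, uniform bounds were proved by Solovej \cite{S1} in Hartree--Fock theory. For the many-body problem they were obtained in the recent OpenAI preprints \cite{OA1,OA2}, which give $N\le Z+CM$ with a universal $C$, and the atomic asymptotics of energies and radii. We do not use those theorems. Our dependence on $M$ is weaker than theirs.
\end{remark}

\begin{remark}
The new difficulty is that the magnetic field is not screened. Suppose the energy of a shell of radius $r$ is known up to an error $e(r)$. Then the shell may generate a dipole field with $|\nabla\times A|^2\asymp\alpha r^3e(r)$ at unit distance. The Thomas--Fermi accuracy $e(r)=o(r^{-7})$ does not keep this quantity bounded. We obtain $e(r)=O(r^{-6})$, which is the size of the Scott term at $r=Z^{-1/3}$, on all scales up to $r=1$.

To do so we replace the outer electrons gradually by a semiclassical Fermi sea. This leads to a weighted estimate of Agmon type. Its conclusion is affine in the energy and holds for all states and fields, so it can be iterated.

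Iteration over radii comes from \cite{S1}. Comparison with the infimum over all $N$, noisy observation of the electrons, and conditioning on removed electrons are used in \cite{OA1}. We localize in Fock space as in \cite{Le}, and the weight in Section~\ref{s5} is Lieb's \cite{L2}. Dipole decay of the minimizing field was noted for the one-particle problem in \cite{I2}. The semiclassical input is taken from \cite{EFS2,SS1}.
\end{remark}

Sections~\ref{s2} and~\ref{s3} contain localized lower and upper estimates. In Section~\ref{s4} we combine them into the screening estimate, and in Section~\ref{s5} we deduce Theorem~\ref{main}. Section~\ref{s6} contains the proof of Corollary~\ref{cor} and some open questions.

\section{Lower estimate}\label{s2}

Write $\|\cdot\|$ for the $L^2$ norm and put
\[
P(w)=\frac{2}{15\pi^2}w_+^{5/2},\qquad
\D(\xi,\xi')=\frac12\iint\frac{d\xi(x)\,d\xi'(y)}{|x-y|},\qquad \D(\xi)=\D(\xi,\xi).
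\]
We denote by $\D'$ the same integral with the diagonal removed. Recall that
\[
\sqrt{8\pi\D(\xi)}=\bigl\|\nabla(|x|^{-1}*\xi)\bigr\|=4\pi\sup_{\|\nabla f\|\le1}\int f\,d\xi .
\]

Fix a chemical potential $\lambda\ge0$. Let $\rho^\TF$ minimize the Thomas--Fermi functional plus $\lambda\int\rho$, let $\F^\TF(\lambda)$ be the minimum, and let $N^\TF(\lambda)=\int\rho^\TF$. We use the following standard facts \cite{LS,L1}. With $W=V-|x|^{-1}*\rho^\TF-\lambda$,
\[
\rho^\TF=P'(W),\qquad
\F^\TF=-\int P(W)-\D(\rho^\TF)=\cE^\TF_{N^\TF}+\lambda N^\TF .
\]
The function $N^\TF=d\F^\TF/d\lambda$ decreases continuously from $Z$ to $0$, and $W$ is non-increasing in $\lambda$. If $W_m$ is the potential of the $m$-th neutral atom, then
\begin{equation}\label{tf}
\max_mW_m-\lambda\le W\le\sum_mW_m,\qquad
W_m\asymp\min\bigl(Z_m|x-\x_m|^{-1},\,|x-\x_m|^{-4}\bigr).
\end{equation}
Moreover, $|x-\x_m|^4W_m\to81\pi^2$ as $Z_m^{1/3}|x-\x_m|\to\infty$.

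Since $N^\TF\le\int P'(V-\lambda)\le CZ^3\lambda^{-3/2}$, we can fix a constant $\lambda_1\ge1$ with $N^\TF(\lambda_1Z^{4/3})\le Z/4$. From now on $0\le\lambda\le\lambda_1Z^{4/3}$.

A \emph{pair} $(\Psi,A)$ consists of a normalized antisymmetric $\Psi\in H^1$ with any number $N\ge0$ of particles, and of $A\in\dot H^1$ with $\nabla\cdot A=0$. Then $\|\nabla\times A\|=\|\partial A\|$. Let $\gamma$ and $\rho$ be the one-particle density matrix and the density of $\Psi$. Let $\av{\cdot}$ denote expectation with respect to $|\Psi|^2$. Put
\[
\nu=\sum_j\delta_{x_j}-\rho^\TF,\qquad \bar\nu=\av\nu=\rho-\rho^\TF .
\]
The functional $\cF(\Psi,A)=(\mathsf H_A\Psi,\Psi)+\lambda N+\alpha^{-1}\|\partial A\|^2$ satisfies
\begin{equation}\label{identity}
\cF(\Psi,A)-\F^\TF=\Tr(T_A-W)\gamma+\int P(W)+\av{\D'(\nu)}+\alpha^{-1}\|\partial A\|^2 .
\end{equation}
By gauge invariance its infimum over pairs is $\F(\lambda)=\inf_N(\E^*_N+\lambda N)$.

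We use the length scales
\begin{gather*}
b=(1+\lambda)^{-1/4},\qquad \varrho_m=\min(Z_m^{-1/3},b),\qquad d(x)=\min_m|x-\x_m|,\\
\ell(x)^{-1}=\sum_m\bigl(|x-\x_m|^2+\varrho_m^2\bigr)^{-1/2},\qquad \Omega_r=\{\ell>r\}.
\end{gather*}
Direct computation gives
\[
cZ^{-1/3}\le\ell,\quad d/M\le\ell\le d+b,\quad |\nabla\ell|\le\min(1,\ell/d),\quad |\partial^n\ell|\le C_n\ell^{1-n}.
\]
Hardy's inequality, and the superharmonicity of $1/\ell$, give respectively
\begin{equation}\label{hardy}
\|f/\ell\|\le C\|\nabla f\|,\qquad \|f\,\nabla\log\ell\|^2\le4\|\nabla f\|^2\qquad(f\in\dot H^1).
\end{equation}

\begin{lemma}\label{tflemma}
There is a constant $C_1\ge2M$ with the following properties.

\textup{(i)} If $\lambda\ge1$, then $W\le0$ on $\{d\ge C_1b\}$, and $Z-N^\TF(\lambda)\asymp\lambda^{3/4}$.

\textup{(ii)} Everywhere $W\le C\ell^{-3}d^{-1}$. The bound $|\partial^nW|\le C_n\ell^{-3}d^{-1-n}$ holds for $n\le3$ on $\{d\le4C_1b\}$, and for all $n$ on $\{\ell\le cb\}$.
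\end{lemma}

\begin{proof}
The upper bound on $W$ follows from \eqref{tf}. The function $W+\lambda$ is subharmonic away from the nuclei, vanishes at infinity, and is at most $Cb^{-4}$ where $d=b$. Hence $W+\lambda\le Cb^{-3}/d$ for $d\ge b$. For $\lambda\ge1$ this gives the sign of $W$ and $Z-N^\TF\le Cb^{-3}$. Comparing with $\lambda=0$ and using the heaviest nucleus, we get
\[
Z-N^\TF\ge\int_{d\ge C_1b}P'(W_m)\ge cb^{-3}.
\]

Where $d\le Cb$ we have $\lambda\le C\ell^{-4}$, so $|W|\le C\ell^{-3}d^{-1}$. Schauder estimates for $\Delta W=4\pi P'(W)$ on $B(x,d/2)$ give three derivatives. Where $\ell\le cb$, \eqref{tf} shows that $W\asymp\sum W_m$. Thus $W$ is positive and of constant order on $B(x,d/2)$, and the bootstrap continues.
\end{proof}

In particular $\rho^\TF\le C\rho^\sharp$, where $\rho^\sharp=\ell^{-9/2}d^{-3/2}$.

Next we smear the charges, as in Onsager's inequality. Let $s=\frac1{10}\min(\ell^2,\ell)$. Let $S$ be the linear operator on measures that replaces $\delta_x$ by the uniform probability measure on $B(x,s(x))$. Thus $S^*f(x)$ is the mean of $f$ over this ball. Put $\omega=\ell^{-1/2}(d+s)^{-3/2}+\ell^{-1}$. Then
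\begin{equation}\label{omega}
\ell(x)^{-2}+s(x)^{-1}+\int_{|y-x|\le3s(x)}\frac{\rho^\sharp(y)}{|x-y|}\,dy\le C\omega(x).
\end{equation}
For $r>0$ define
\begin{gather*}
\|v\|_r^2=\int_{\Omega_r}\bigl(|\nabla v|^2+\ell^{-2}v^2\bigr),\qquad
\|\xi\|_{r,*}=\sup\Bigl\{\int f\,d\xi:\ f\in C_0^\infty(\Omega_r),\ \|\nabla f\|\le1\Bigr\},\\
\sn_r=\int_{\Omega_r}\omega\,(\rho+\rho^\TF),\qquad \sm_r=r^{-3}\int_{\Omega_r}|\partial A|^2 .
\end{gather*}
For $r\le1$, call $\eta$ an \emph{$r$-cutoff} if $0\le\eta\le1$, $|\partial^n\eta|\le C_n\ell^{-n}$, and $\eta=0$ on $\{\ell\le4r\}$. Constants below may depend on these $C_n$. We always put $\chi=(1-\eta^2)^{1/2}$. Note that $\eta=1$ is an $r$-cutoff for $r=cZ^{-1/3}$.

\begin{lemma}\label{onsager}
For every pair and every $r$-cutoff $\eta$,
\begin{gather}
\av{\D'(\nu)-\D'(\chi^2\nu)}\ge\av{\D(S\nu)-\D(S(\chi^2\nu))}-C\sn_r,\label{ons}\\
\sn_r\le Cr^{-11/2}+Cr^{-5/2}\av{\|S\nu\|_{r/2,*}^2}^{1/2}.\label{nr}
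\end{gather}
\end{lemma}

\begin{proof}
By Newton's theorem the kernel
\[
\bigl(1-\chi^2(x)\chi^2(y)\bigr)\bigl(|x-y|^{-1}-2\D(S\delta_x,S\delta_y)\bigr)
\]
is non-negative. It vanishes unless $|x-y|\le3s(x)$ and $x\in\Omega_r$. In the difference of the two expectations in \eqref{ons}, we drop its electron--electron and background--background contributions. The mixed contribution and the self-energies of the smeared electrons are bounded by \eqref{omega}.

For \eqref{nr}, let $f$ be $\omega$ times a smooth function of $\ell/r$ that equals $1$ on $\Omega_{3r/4}$ and $0$ outside $\Omega_{2r/3}$. Then $S^*f\asymp\omega$ on $\Omega_r$. Integration gives $\int S^*f\,\rho^\TF\le Cr^{-5}\log(2/r)$ and $\|\nabla f\|^2\le Cr^{-5}$. Now test $S\bar\nu$ against $f$.
\end{proof}

We turn to the one-particle term. Let $B$ be a ball of radius $t$, let $f\ge c/t$, and let $\varphi\in C_0^\infty(B)$ with $|\partial^n\varphi|\le C_nt^{-n}$. Consider potentials $U$ with
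\begin{equation}\label{U}
|\partial^nU|\le C_nf^2t^{-n}\quad\text{on }B.
\end{equation}
Erd\H os, Fournais and Solovej \cite[Theorem 3.1]{EFS2} proved that there is $\epsilon_0>0$ such that, if \eqref{U} holds for all $n$, then for every $\beta>0$ and every $A$
\begin{equation}\label{efs}
\Tr^-\varphi(T_A-U)\varphi\ge-\int\varphi^2P(U)-C_\beta f^2(ft)^{2-\epsilon_0}-\beta f^2t\int_{5B}|\partial A|^2 .
\end{equation}
(Their last integral is over $2B$.) We may assume $\epsilon_0\le1$.

If \eqref{U} is known only for $n\le2$, then \eqref{efs} holds with $(ft)^{7/3}$ in place of $(ft)^{2-\epsilon_0}$. To see this, use the IMS formula on the scale $\tau t$, where $\tau=\min(1,(ft)^{-1/3})$. On each small ball, majorize $U$ plus the localization error by an affine function within $Cf^2\tau^2$ of $U$, and apply \eqref{efs}. The errors add up to
\[
Cf^5t^3\tau^2+C\tau^{-3}f^2(f\tau t)^2\le Cf^2(ft)^{7/3}.
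\]

Near the nuclei we use a different bound. Let $\kappa'<\kappa_c$, $z_m\ge0$ and $z=\sum z_m$. Let $0\le\gamma'\le1$ have its density supported in a set $E$ of volume at most $C_0z^{-3}$. Then
\begin{equation}\label{core}
\Tr\Bigl(T_A-\sum_m\frac{z_m}{|x-\x_m|}-C_0z^2\Bigr)\gamma'\ge-C_{\kappa',C_0}\,z^2-\frac z{\kappa'}\|\nabla\times A\|^2 .
\end{equation}
Indeed, with a small $\epsilon>0$ and $z'=z/(1-\epsilon)$, the left side equals
\[
(1-\epsilon)\sum_m\frac{z_m}z\Tr\Bigl(T_A-\frac{z'}{|x-\x_m|}+z'^2\Bigr)\gamma'+\epsilon\Tr(T_A-C'z^2\mathbf 1_E)\gamma'
\]
for a suitable $C'$. To the first term apply \eqref{kc}, rescaled, with a coupling between $\kappa'$ and $\kappa_c$. To the second apply Young's inequality and the magnetic Lieb--Thirring inequality \cite{LLS}
\[
\Tr^-(T_A-U)\ge-C\int U_+^{5/2}-C\|\nabla\times A\|^{3/2}\|U_+\|_{L^4}.
\]

Fix a finite smooth partition $\sum_j\varphi_j^2+\varphi_\infty^2=1$ of Whitney type with these properties.
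\begin{itemize}
\item The function $\varphi_\infty$ is supported in $\{d\ge C_1b\}$, and $|\nabla\varphi_\infty|\le C/\ell$.
\item Each $\varphi_j$ is supported in a ball $B_j\subset\{d\le4C_1b\}$ of radius $t_j=c(d_j+\ell_j^3)\le\ell_j/100$, and $|\partial^n\varphi_j|\le C_nt_j^{-n}$. Here $d_j$ and $\ell_j$ are the values at the centre.
\item The balls $5B_j$ have bounded overlap.
\end{itemize}
Call $B_j$ \emph{singular} if $d_j<\ell_j^3$ and \emph{regular} otherwise. On regular balls Lemma~\ref{tflemma} gives \eqref{U} for $W$, with $f_j^2=\ell_j^{-3}t_j^{-1}$. There are $O(1)$ balls of each dyadic radius. Hence, summing over the balls with $\ell_j\ge r$, for any $p,\epsilon>0$,
\begin{equation}\label{sums}
\sum\ell_j^{-p}(\ell_j^3/t_j)^{\epsilon}+\sum\ell_j^{-p}(t_j/\ell_j)^{\epsilon}\le C_{p,\epsilon}\,r^{-p}.
\end{equation}

\begin{proposition}\label{lower}
For every pair and every $r$-cutoff $\eta$,
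\[
\Tr(T_A-W)\eta\gamma\eta+\int\eta^2P(W)\ge-C\bigl(r^{-6}+b^{-19/3}+\sn_r\bigr)-C\sm_r .
\]
If $\eta=1$ and $r=cZ^{-1/3}$, the term $C\sm_r$ may be replaced by $(1-c)\alpha^{-1}\|\partial A\|^2$.
\end{proposition}

\begin{proof}
Apply the IMS formula. On $\supp\varphi_\infty$ both $W$ and the localization error are at most $C\omega$, and we use $T_A\ge0$.

On a regular ball apply \eqref{efs} with $\varphi=\eta\varphi_j$ and $U=W+Ct_j^{-2}$. The magnetic error is $\beta\ell_j^{-3}\int_{5B_j}|\partial A|^2$. The other errors are at most $C\ell_j^{-6}(\ell_j^3/t_j)^{\epsilon_0/2}$ if $\ell_j\le cb$. If $\ell_j>cb$, the version with two derivatives gives $C\ell_j^{-19/3}(t_j/\ell_j)^{1/6}$.

On a singular ball use \eqref{core} with $z\asymp\ell_j^{-3}$. Before doing so, subtract from $A$ its mean over $2B_j$ by a gauge transformation, and cut it off between $B_j$ and $2B_j$. By the Poincar\'e inequality the error is $C\ell_j^{-6}+C\ell_j^{-3}\int_{2B_j}|\partial A|^2$. Summation by \eqref{sums} proves the first claim.

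For the second claim fix $\kappa'\in(\kappa,\kappa_c)$. Treat all singular balls with $\ell_j^{-3}\ge\beta Z$ at once: apply \eqref{core} with $z_m=Z_m$ to the sum of the corresponding $\varphi_j\gamma\varphi_j$, using $W\le V$. The total coefficient of $\|\partial A\|^2$ is now at most $(1/\kappa'+C\beta)Z$. For small $\beta$ this is at most $(1-c)/\alpha$.
\end{proof}

\section{Upper estimate}\label{s3}

Solovej and Spitzer (\cite[Section 4]{SS1}, restated in \cite[Theorem 4.1]{SS2}) proved the following. If \eqref{U} holds for $n\le3$, there is a spin-independent trace-class operator $0\le g\le1$ with
\begin{equation}\label{ss}
\begin{gathered}
\Tr(-\Delta-U)\varphi g\varphi\le-\int\varphi^2P(U)+Cf^2(ft)^{9/5},\\
|\rho_g-P'(U)|\le Cf^3(ft)^{-9/10}\quad\text{on }B.
\end{gathered}
\end{equation}
Averaging $g$ with its complex conjugate, we may take it real.

To include a field $A'$ we use local gauges, as in \cite{EFS2}. Take a partition $\sum\psi_i^2=1$ on a scale $\tau\le t$. Let $A_i'$ be the mean of $A'$ over the ball supporting $\psi_i$. Replace $g$ by $\sum_ie^{-iA_i'\cdot x}\psi_ig\psi_ie^{iA_i'\cdot x}$. This preserves the density and the bounds $0\le g\le1$. The terms linear in $A'-A_i'$ vanish, because the original $g$ is real and spin-independent. So passing from $-\Delta$ to $T_{A'}$ costs
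\[
\int\varphi^2\rho_g\sum_i\bigl(|\nabla\psi_i|^2+\psi_i^2|A'-A_i'|^2\bigr)\le Cf^3\bigl(t^3\tau^{-2}+\tau^2\|\partial A'\|_{L^2(5B)}^2\bigr).
\]
Optimizing in $\tau$, we obtain \eqref{ss} for $T_{A'}$ with the additional energy error
\begin{equation}\label{gauge}
Cf^3t^{3/2}\|\partial A'\|_{L^2(5B)} .
\end{equation}

\begin{proposition}\label{upper}
Let $\eta$ be an $r$-cutoff. Let $w$ be supported in $\{\ell\le b\}$, with $|\partial^nw|\le\ell^{-4-n}$ for $n\le3$. Let $A'\in\dot H^1$ be harmonic in $B(\x_m,\ell(\x_m)/2)$ for each $m$ with $\ell(\x_m)\ge r$. Then there is $g=\sum_j\eta\varphi_jg_j\varphi_j\eta$, with trace-class $0\le g_j\le1$, such that
\[
\Tr(T_{A'}-W+w)g+\int\eta^2P(W-w)\le Cr^{-6}+Cr^{-3}\int_{\Omega_r}|\partial A'|^2 .
\]
Moreover, $\xi_0=\rho_g-\eta^2P'(W-w)$ satisfies $|\xi_0|\le C\eta^2\rho^\sharp$ and $\D(\xi_0)\le Cr^{-26/5}$.
\end{proposition}

\begin{proof}
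On regular balls use the construction above with $U=W-w$ and $\varphi=\eta\varphi_j$. On singular balls put $g_j=0$. In both cases the ball contributes at most $C\ell_j^{-6}(\ell_j^3/t_j)^{1/10}$ to the non-magnetic energy error, and at most $C\ell_j^{-13/5}(t_j/\ell_j)^{11/20}$ to $\D(\xi_0)^{1/2}$. By Lemma~\ref{tflemma}, $\varphi_\infty$ contributes $O(1)$ to each. We sum by \eqref{sums}.

The error \eqref{gauge} equals $C\ell_j^{-9/2}\|\partial A'\|_{L^2(5B_j)}$. For the balls meeting $\supp\eta$,
\[
\|\partial A'\|_{L^2(5B_j)}\le C(t_j/\ell_j)^{3/2}\|\partial A'\|_{L^2(\Omega_r)} .
\]
This is trivial if $d_j\ge\ell_j/10$, and follows from harmonicity otherwise. So these errors add up to at most $Cr^{-9/2}\|\partial A'\|_{L^2(\Omega_r)}$.
\end{proof}

The sea $g$ can be glued to a correlated state without leaving a gap between them.

\begin{lemma}\label{glue}
Let $\eta$, $A'$ and $g$ be as in Proposition~\ref{upper}, let $\chi$ be Lipschitz, and put $\xi=\rho_g-\eta^2\rho^\TF$. Then for every $\Psi$
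\begin{multline*}
\F-\F^\TF\le\Tr(T_{A'}-W)(\chi\gamma\chi+g)+\int P(W)\\
+\av{\D'(\chi^2\nu)}+2\D(\chi^2\bar\nu,\xi)+\D(\xi)+\alpha^{-1}\|\partial A'\|^2 .
\end{multline*}
\end{lemma}

\begin{proof}
The map $u\mapsto(\chi u,(\eta\varphi_ju)_j,\eta\varphi_\infty u)$ is an isometry of $L^2(\bR^3,\mathbb C^2)$ into a direct sum of copies of this space. It identifies our Fock space with a tensor factor of the Fock space over the sum. On the latter take the product of $\Psi$, the quasi-free states with density matrices $g_j$, and the vacuum. Its restriction to our factor commutes with the particle number. So its total energy in the field $A'$, including $\lambda N$, is at least $\F$. Also $\|\nabla\times A'\|\le\|\partial A'\|$.

The one-particle density matrix of the restriction is $\chi\gamma\chi+g$. Let $\rho_2$ be the pair density of $\Psi$. Expanding the four-point function, we find that the pair density of the restriction is
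\[
\chi^2(x)\chi^2(y)\rho_2(x,y)+(\chi^2\rho)(x)\rho_g(y)+\rho_g(x)(\chi^2\rho)(y)+\rho_g(x)\rho_g(y)
\]
minus exchange terms $\operatorname{tr}_{\mathbb C^2}\gamma_1(x,y)\gamma_2(y,x)$ with $\gamma_1,\gamma_2\in\{\chi\gamma\chi,g\}$. The Coulomb integral of each exchange term is a positive multiple of
\[
\int|p|^{-2}\Tr\bigl(e^{ip\cdot x}\gamma_1e^{-ip\cdot x}\gamma_2\bigr)\,dp\ge0 .
\]
We drop these terms and use \eqref{identity}.
\end{proof}

Now take $\eta=1$ and $r=cZ^{-1/3}$. Proposition~\ref{upper} and Lemma~\ref{glue}, with $w=0$ and $A'=0$, give $\F-\F^\TF\le CZ^2$. Identity \eqref{identity}, Lemma~\ref{onsager} and Proposition~\ref{lower} give
\[
\cF(\Psi,A)-\F^\TF\ge\tfrac12\av{\D(S\nu)}+c\alpha^{-1}\|\partial A\|^2-C(Z^2+b^{-19/3}).
\]
In particular $\F$ is finite and $\E^*_\infty\ge-CZ^{7/3}$. Define
\begin{equation}
\delta=\delta(\Psi,A)=\cF(\Psi,A)-\F+b^{-19/3}\ge1 .
\end{equation}
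We have proved that every pair satisfies
\begin{equation}\label{base}
\av{\D(S\nu)}+\alpha^{-1}\|\partial A\|^2\le C(\delta+Z^2).
\end{equation}

\section{Screening estimate}\label{s4}

Let $u=|x|^{-1}*S\nu$ and $\bar u=\av u$. We measure the mean potential, the charge and the current in $\Omega_r$ by
\[
\cD_r=\|\bar u\|_r^2+\av{\|S\nu\|_{r,*}^2}+\alpha^{-1}\|\Delta A\|_{r,*}^2 .
\]
This quantity is non-increasing in $r$. For fixed $A$ it is a convex function of the law of the electron positions. By \eqref{base} and \eqref{hardy},
\begin{equation}\label{base2}
\cD_r\le C(\delta+Z^2)\qquad\text{for all }r>0.
\end{equation}
Away from the nuclei the term $Z^2$ can be removed.

\begin{theorem}\label{screen}
For every pair and every $0<r\le b$ we have $\cD_r\le C(\delta+r^{-6})$.
\end{theorem}

We need two lemmas. The first gives the cost of an unsharp measurement.

\begin{lemma}\label{measure}
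Let $(\Psi,A)$ be a pair, $\tau>0$, and $F=\sum_jf(x_j)+\mathrm{const}$ with $f$ bounded and Lipschitz. There are a probability measure $\mathsf p$ on $\bR$ and pairs $(\Psi_t,A)$ such that $|\Psi|^2=\int|\Psi_t|^2\,d\mathsf p(t)$, $|F-t|\le\tau$ on $\supp\Psi_t$, and
\begin{equation}\label{cost}
\int\delta(\Psi_t,A)\,d\mathsf p(t)\le\delta(\Psi,A)+C\tau^{-2}\int|\nabla f|^2\rho .
\end{equation}
For every bounded function $G$ of the positions,
\begin{equation}\label{cov}
|\av{FG}|\le\bigl(\av{F^2}^{1/2}+\tau\bigr)\Bigl(\int\av G_{\Psi_t}^2\,d\mathsf p(t)\Bigr)^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
Take a real even $\psi\in C_0^\infty(-1,1)$ with $\int\psi^2=1$. Let $\Psi_t$ be the normalization of $\tau^{-1/2}\psi((F-t)/\tau)\Psi$, and let the squared norm of this function be the density of $\mathsf p$. Then \eqref{cost} is the IMS formula. Since $\psi$ is even, $\av{FG}=\int t\,\av G_{\Psi_t}\,d\mathsf p(t)$. The Cauchy--Schwarz inequality gives \eqref{cov}.
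\end{proof}

Only mean values of $G$ occur in \eqref{cov}. This matters because we have no uniform bound on the fluctuations of the field of the inner electrons.

The second lemma says that inner currents produce at most a dipole field.

\begin{lemma}\label{dipole}
If $A\in\dot H^1$ and $\nabla\cdot A=0$, then
\[
\|\partial A\|_{L^2(\Omega_r)}\le C\sum_{j\ge0}2^{-3j/2}\|\Delta A\|_{2^{-j}r,*}.
\]
\end{lemma}

\begin{proof}
By duality it suffices to bound $\int\partial A\cdot\partial f$ for vector fields $f\in\dot H^1$ with $\|\partial f\|\le1$ that are harmonic in $\{\ell<r\}$. On $\{\ell\le r/2\}$ such a field satisfies $|f|\le Cr^{-1/2}$ and $|\partial f|\le Cr^{-3/2}$.

Multiply $f$ by a smooth function of $\ell/r$ that equals $1$ for $\ell\le r/4$ and $0$ for $\ell\ge r/2$, and call the result $f_1$. It satisfies the last two bounds everywhere. The difference $f-f_1$ contributes at most $C\|\Delta A\|_{r/8,*}$.

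Since $\nabla\cdot A=0$, we may subtract gradients from $f_1$. Take $\psi\in C_0^\infty(B(0,1))$ equal to $1$ near $0$. For $m=1,\dots,M$ in turn, subtract
\[
\nabla\bigl[\psi\bigl((x-\x_m)/a_m\bigr)\,(x-\x_m)\cdot e_m\bigr],\qquad a_m=\min\bigl(r,\min_{m'<m}|\x_m-\x_{m'}|\bigr),
\]
where $e_m$ is the value of the current field at $\x_m$. By induction $|e_m|\le Cr^{-3/2}a_m$, so each step preserves the two bounds and the earlier zeros.

The final field vanishes at all nuclei and is supported in $\{d\le Cr\}$. It is therefore bounded by $Cr^{-3/2}\ell$. Decompose it dyadically in $\ell$, keeping the region $\ell\ge r$ in one piece. The set $\{\ell\le2^{-j}r\}$ has volume at most $C2^{-3j}r^3$. So the gradient of the $j$-th piece has norm at most $C2^{-3j/2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{screen}]
\emph{Step 1. The induction.} We shall choose, in this order, constants $\eps$ small, $\Lambda$ large, $\theta$ small, $J$, $L$, $K_0$ large, and $r_*$ small. Put $r_n=J\Lambda^nZ^{-1/3}$ and consider the statement
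\begin{equation}\label{hyp}
\cD_{r_n}\le(L+r_n^{1/4})\,\delta+K_nr_n^{-6}\qquad\text{for all pairs}.
\end{equation}
For $n=0$ it follows from \eqref{base2}. We pass from $n$ to $n+1$ as long as $r_n\le r_*b$.

Call $n$ \emph{exceptional} if $r_n/J\le\ell(\x_m)\le Jr_{n+1}$ for some $m$. For such $n$ we use only monotonicity and put $K_{n+1}=\Lambda^6K_n$. For all other $n$ we shall prove the next statement with $K_{n+1}=K_n$. The number of exceptional $n$ is bounded in terms of $M$ and $J$, so the $K_n$ are bounded independently of $r_*$. The theorem then follows from \eqref{hyp}, \eqref{base2} and monotonicity in $r$.

So let $n$ be non-exceptional, and assume \eqref{hyp} up to $n$. Write
\[
r=r_n,\quad R=\Lambda r,\quad K=K_n,\quad X=2L\delta+Kr^{-6},\quad \cA=\{3r\le\ell\le2R\}.
\]
Thus $\cD_r\le X$. The symbol $o(1)$ refers to $r_*\to0$ with the other constants fixed. Call a quantity \emph{negligible} if it is bounded by
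\[
\bigl(C_\eps\Lambda^{-6.02}+C_\Lambda\theta+C_\Lambda J^{-3}+o(1)\bigr)X+C_\Lambda\bigl(\delta+K^{1/2}r^{-6}\bigr).
\]
Here $C_\Lambda$ may also depend on $\eps$. By the order in which the constants are chosen, a negligible quantity can be made smaller than $\frac14\Lambda^{-6}X$. We write $a\preceq a'$ if $(a-a')_+$ is negligible.

\emph{Step 2. Consequences of the hypothesis.} For all $r'\le r$ we have
\[
\cD_{r'}\le2L\delta+\min(\Lambda^6Kr'^{-6},CZ^2).
\]
The sum of $r'^{3/2}\min(K^{1/2}r'^{-3},Z)$ over dyadic $r'$ is at most $CK^{1/4}Z^{1/2}$. So \eqref{nr} and Lemma~\ref{dipole} give
\begin{equation}\label{nm}
\sn_r\le C_\Lambda r^{1/2}X,\qquad \sm_r\le C\alpha r^{-3}L\delta+C_\Lambda\,\alpha Z\,K^{1/2}r^{-6}.
\end{equation}
Since $\alpha r^{-3}\le\kappa J^{-3}$, both quantities are negligible.

Put $q=P''(W)=W_+^{1/2}/(2\pi^2)$. We claim that
\begin{equation}\label{q}
17.95\,d^{-2}\le4\pi q\le C\ell^{-2}\qquad\text{on }\cA .
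\end{equation}
Let $x\in\cA$ and let $\x_m$ be the nearest nucleus. Then $\ell(\x_m)\le2(M+1)R$. As $n$ is not exceptional, $\ell(\x_m)<r/J$. Hence $d(x)\ge\ell(x)/2$, which gives the upper bound. Moreover, some $m'$ satisfies $|\x_m-\x_{m'}|+\varrho_{m'}\le Cr/J<b$, so that $\varrho_{m'}=Z_{m'}^{-1/3}$. For large $J$ the number $d^4W_{m'}(x)$ is therefore close to $81\pi^2$, while $\lambda d^4=o(1)$. Now \eqref{tf} gives the lower bound, since $\frac2\pi(81\pi^2)^{1/2}=18$.

\emph{Step 3. Reduction to concentrated pairs.} Let $\psi$ be a smooth function of $\ell/r$, with values in $[0,1]$, equal to $0$ for $\ell\le3r/2$ and to $1$ for $\ell\ge2r$. Put
\[
u_2=|x|^{-1}*(\psi S\nu),\qquad u_1=u-u_2,\qquad v=u_2+\av{u_1},\qquad\hat v=v-\bar u=u_2-\av{u_2}.
\]
In $\Omega_{2r}$ the function $u_1$ is harmonic and $-\Delta v=4\pi S\nu$. By \eqref{hardy}, every pair satisfies
\begin{equation}\label{v}
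\av{\|\nabla u_2\|^2}+\av{\|v\|_r^2}\le C\cD_r\le CX .
\end{equation}
We shall often use that $|\int f\,d\xi|\le C\|f\|_r\D(\xi)^{1/2}$ when $\xi$ is supported in $\Omega_{2r}$.

Cover $\cA$ by cubes from a grid of side $\theta r$. Call a pair \emph{concentrated} if the mean of $u_2$ over each cube lies almost surely in an interval of length $2/r$. For such pairs the Poincar\'e inequality gives
\begin{equation}\label{conc}
r^{-2}\Bigl\langle\int_{\cA}\hat v^2\Bigr\rangle\le\bigl(C\theta^2+o(1)\bigr)X .
\end{equation}
In Steps 4--6 we prove that
\begin{equation}\label{claim}
\cD_R\text{ is negligible for every concentrated pair with }\delta\le r^{-13/2}.
\end{equation}
If instead $\delta>r^{-13/2}$, then $\cD_R\le\cD_r\le(L+r^{1/4}+Kr^{1/2})\delta$. Granting \eqref{claim}, all concentrated pairs therefore satisfy
\begin{equation}\label{both}
\cD_R\le(L+r^{1/4}+Kr^{1/2})\,\delta+\tfrac14KR^{-6}.
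\end{equation}

The mean of $u_2$ over a cube has the form $\sum f(x_j)+\mathrm{const}$, where $f$ is supported in $\Omega_r$ and $|\nabla f|\le C_{\Lambda,\theta}\ell^{-2}$. Given any pair, apply Lemma~\ref{measure} with $\tau=1/r$ to each of the $C_{\Lambda,\theta}$ cubes in turn. The resulting pairs are concentrated. On average $\delta$ increases by at most $C_{\Lambda,\theta}\sn_r=O(r^{1/2})X$. Averaging \eqref{both} and using convexity, we get
\[
\cD_R\le\bigl(L+r^{1/4}+O(r^{1/2})\bigr)\delta+\bigl(\tfrac14+o(1)\bigr)KR^{-6}.
\]
For small $r_*$ this is \eqref{hyp} for $n+1$. It remains to prove \eqref{claim}.

\emph{Step 4. Replacement of the outer electrons and field.} Let $k=3.01$. Choose a smooth non-decreasing function $\vartheta_0$ on $(0,\infty)$ that is a positive multiple of $t^k$ near $0$, equals $\pi/2$ for $t\ge1$, and satisfies $t\vartheta_0'\le\min(k\vartheta_0,\eps)$. Let $\vartheta$ be $\vartheta_0(\ell/R)$ times a smooth non-decreasing function of $\ell/r$ that equals $0$ for $\ell\le4r$ and $1$ for $\ell\ge5r$.

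Then $\eta=\sin\vartheta$ is an $r$-cutoff equal to $1$ on $\Omega_R$, and $\chi=\cos\vartheta$. For large $\Lambda$,
\begin{equation}\label{eta}
|\nabla\vartheta|\le\frac\eps\ell,\qquad
|\nabla\eta|\le\begin{cases}k\eta|\nabla\log\ell|&\text{if }\ell\ge5r,\\ C_\eps\Lambda^{-k}r^{-1}&\text{if }\ell\le5r.\end{cases}
\end{equation}
Let $\bar r$ be a value of $\ell$ at which $\eta=\sqrt\eps$. Let $0\le\varphi\le1$ be a smooth cutoff that equals $1$ for $4r\le\ell\le\bar r$ and is supported in $\{3r\le\ell\le2\bar r\}\subset\cA$. Then $\eta\le2\sqrt\eps$ on $\supp\varphi$.

Let $w$ be $\varphi$ times the mollification of $\bar u$ on the scale $\theta r$. Since $X=O(r^{-13/2})$,
\[
\|w-\varphi\bar u\|\le C\theta rX^{1/2},\qquad
|\partial^jw|\le C_{\Lambda,\theta}\,r^{-j-1/2}X^{1/2}=o(1)\,\ell^{-4-j}\quad(j\le3).
\]
In particular $|w|=o(1)W$ on $\cA$, by \eqref{q}.

Let $A'$ be $A$ minus its $\dot H^1$-orthogonal projection onto the closure of $C_0^\infty(\Omega_R)$. Then $A'=A$ outside $\Omega_R$, $A'$ is harmonic in $\Omega_R$, and
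\[
\|\partial A\|^2-\|\partial A'\|^2=\|\Delta A\|_{R,*}^2 .
\]
Since $n$ is not exceptional, $\ell(\x_m)\ge r$ implies $\ell(\x_m)>JR$. So Proposition~\ref{upper} applies to $\eta$, $w$, $A'$, and its error is negligible by \eqref{nm}. Taylor's formula gives
\begin{align*}
\Tr(T_{A'}-W)g+\int\eta^2P(W)&\preceq\int\eta^2\bigl(P(W)-P(W-w)-wP'(W-w)\bigr)-\int w\xi_0\\
&\preceq\frac12\int\eta^2q\varphi^2\bar u^2 .
\end{align*}
It also shows that $\xi=\rho_g-\eta^2\rho^\TF$ has the form
\begin{equation}\label{xi}
\xi=-\eta^2q\varphi\bar u+\xi_1,\qquad \D(\xi_1)\le\bigl(C\theta^2+o(1)\bigr)X,\qquad \supp\xi_1\subset\supp\eta .
\end{equation}

We now subtract the inequality of Lemma~\ref{glue} from \eqref{identity}; the left side is then at most $\delta$. In \eqref{identity} we split the kinetic energy by the IMS formula for $\chi$ and $\eta$, at a cost $C\sn_r$. The terms containing $\chi\gamma\chi$ cancel, and Proposition~\ref{lower} bounds the term containing $\eta\gamma\eta$.

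For the Coulomb terms we use \eqref{ons}. We also replace $\chi^2\bar\nu$ by $S(\chi^2\bar\nu)$ in $\D(\chi^2\bar\nu,\xi)$. This costs $C\sn_r$ by \eqref{omega}, since $|\xi|\le C\eta^2\rho^\sharp$. With $\nu_\eta=S(\eta^2\nu)$, the Coulomb terms become
\[
\av{\D(S\nu)-\D(S\nu-\nu_\eta+\xi)}=\Bigl\langle\int u\,\nu_\eta-\D(\nu_\eta-\xi)\Bigr\rangle-\int\bar u\,\xi .
\]
Using \eqref{xi} and $\varphi-\varphi^2/2\ge\varphi/2$, we arrive at
\begin{equation}\label{swap}
\alpha^{-1}\|\Delta A\|_{R,*}^2+\Bigl\langle\int u\,\nu_\eta-\D(\nu_\eta-\xi)\Bigr\rangle+\frac12\int\eta^2q\varphi\bar u^2\preceq0 .
\end{equation}

The commutator $\zeta=\nu_\eta-\eta^2S\nu$ is supported in $\cA$. There $s/\ell\le R$, so $|\zeta|\le CR\,\psi(S\nu+2S\rho^\TF)$. By \eqref{v},
\begin{equation}\label{zeta}
\av{\D(\zeta)}\le CR^2(X+r^{-7})=o(1)X .
\end{equation}

\emph{Step 5. Correlation with the inner electrons.} We show that $u$ may be replaced by $v$ in \eqref{swap}. The difference $u-v=u_1-\av{u_1}$ is harmonic in $\Omega_{2r}$. Let $\psi_1$ be a smooth function of $\ell/r$ that rises from $0$ to $1$ in $E=\{2.2r\le\ell\le2.5r\}$. Green's formula gives, for $x\in\Omega_{3r}$,
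\begin{gather*}
(u-v)(x)=r^{-3}\int_Ep_z(x)\,(u-v)(z)\,dz,\\
p_z(x)=\frac{r^3}{4\pi}\bigl(\Delta\psi_1(z)+2\nabla\psi_1(z)\cdot\nabla_z\bigr)\frac1{|x-z|}.
\end{gather*}
In $\Omega_{3r}$ the function $p_z$ is harmonic and $|p_z|+\ell|\nabla p_z|\le Cr/\ell$. By the mean value property,
\[
\Bigl\langle\int(u-v)\,\nu_\eta\Bigr\rangle=r^{-3}\int_E\av{F_z\,u_1(z)}\,dz,\qquad F_z=\int\eta^2p_z\,d(\nu-\bar\nu).
\]
We can rewrite
\[
F_z=-\frac1{4\pi}\int\hat v\,\Delta(\eta^2p_z)+\int p_z\,(\zeta-\av\zeta).
\]
The function $\Delta(\eta^2p_z)$ is supported in $\cA$ and bounded by $C_\Lambda r^{-2}$. So \eqref{conc} and \eqref{zeta} give $\av{F_z^2}\le r(C_\Lambda\theta^2+o(1))X$.

On the other hand, \emph{every} pair satisfies $\av{u_1(z)}^2\le Cr^{-1}(2L\delta+Kr^{-6})$ for $z\in E$. This follows from \eqref{v}, since $\av{u_1}=\bar u-\av{u_2}$ is harmonic near $z$. Apply \eqref{cov} with $F=F_z$, $G=u_1(z)$ and $\tau=1$. The last term of \eqref{cost} is at most $C\sn_r=o(1)X$. Hence
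\[
|\av{F_zu_1(z)}|\le C\bigl(\av{F_z^2}^{1/2}+1\bigr)(X/r)^{1/2}\le\bigl(C_\Lambda\theta+o(1)\bigr)X .
\]
Since $E$ has volume at most $Cr^3$, the error is negligible.

\emph{Step 6. The weighted estimate.} Put $y=\eta v$ and $\bar y=\av y=\eta\bar u$. Integration by parts gives
\[
4\pi\int v\,\eta^2S\nu=\|\nabla y\|^2-\|v\nabla\eta\|^2 .
\]
For $\|\nabla f\|\le1$, by \eqref{eta} and \eqref{hardy},
\[
4\pi\int f\eta^2S\nu=\int(\eta\nabla f+2f\nabla\eta)\cdot(\nabla y-v\nabla\eta)\le(1+C\eps)\|\nabla y\|+C\eps\|v\nabla\eta\| .
\]
This bounds $(8\pi\D(\eta^2S\nu))^{1/2}$. In the same way, \eqref{q} and $\eta\varphi\le2\sqrt\eps$ give $\D(\eta^2q\varphi\bar u)\le C\eps\|\nabla\bar y\|^2$. We insert these estimates, \eqref{xi} and \eqref{zeta} into \eqref{swap}, and multiply by $8\pi$:
\begin{equation}\label{agmon}
\frac{8\pi}\alpha\|\Delta A\|_{R,*}^2+(1-C\sqrt\eps)\av{\|\nabla y\|^2}+4\pi\int q\varphi\bar y^2\preceq(2+C\sqrt\eps)\av{\|v\nabla\eta\|^2}.
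\end{equation}

By \eqref{conc} we may replace $v$ by $\bar u$ on the right. The region $\ell\le5r$ then contributes at most $C_\eps\Lambda^{-2k}X$, which is negligible. Where $\eta\ge\sqrt\eps$ we have $|\nabla\eta|\le\sqrt\eps\,\eta/\ell$. In the remaining region $\varphi=1$. Therefore
\[
\av{\|v\nabla\eta\|^2}\preceq k^2\int\varphi\,|\nabla\log\ell|^2\bar y^2+C\eps\|\nabla\bar y\|^2 .
\]
By \eqref{q}, $4\pi q\ge17.95|\nabla\log\ell|^2$ on $\supp\varphi$. Since $2k^2=18.1202$, for small $\eps$ we have $(2+C\sqrt\eps)k^2-17.95\le\frac15$. The second inequality in \eqref{hardy} gives
\[
\tfrac15\|\bar y\,\nabla\log\ell\|^2\le\tfrac45\av{\|\nabla y\|^2}.
\]
So for small $\eps$, \eqref{agmon} shows that $\alpha^{-1}\|\Delta A\|_{R,*}^2+\frac1{10}\av{\|\nabla y\|^2}$ is negligible.

On $\Omega_R$ we have $\bar y=\bar u$ and $-\Delta y=4\pi S\nu$. Hence $\|\bar u\|_R^2+\av{\|S\nu\|_{R,*}^2}\le C\av{\|\nabla y\|^2}$. This proves \eqref{claim} and the theorem.
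\end{proof}

\section{Excess charge and ionization energy}\label{s5}

Theorem~\ref{screen} gives $\cD_b\le C\delta$ for every pair, and with \eqref{nr} also $\sn_b\le C\delta$. We draw two consequences.

First, for each constant $a\ge2M$ there is a function $f$ with
\begin{equation}\label{count}
\mathbf 1_{\{d\le ab\}}\le f\le1,\qquad\Bigl|\int f\,(\rho-\rho^\TF)\Bigr|\le C_a(b\delta)^{1/2}.
\end{equation}
Indeed, let $f_0$ decrease linearly in $d$ from $1$ at $d=2ab$ to $0$ at $d=4ab$, and put $f=S^*f_0$. The integral then equals $\frac1{4\pi}\int\nabla f_0\cdot\nabla\bar u$, and $\nabla f_0$ is supported in $\Omega_b$.

Second,
\begin{equation}\label{pot}
\Phi_\Psi:=V-|x|^{-1}*\rho\le C_2\,\frac{b^{-3}+(b\delta)^{1/2}}d\qquad\text{on }\{d\ge2Mb\}.
\end{equation}
Indeed, by Newton's theorem $\Phi_\Psi$ is at most
\[
V-|x|^{-1}*S\rho=W+\lambda-\bar u+O(\omega),
\]
which is subharmonic away from the nuclei. Its mean over a ball of radius $b$ centred on $\{d=2Mb\}$ is at most $Cb^{-4}+C(\delta/b)^{1/2}$. Comparison with a multiple of $\sum|x-\x_m|^{-1}$ gives \eqref{pot}.

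Now we remove the outer electrons. Given a Lipschitz function $\vartheta$ with values in $[0,\pi/2]$, mark each electron independently with probability $\sin^2\vartheta(x_j)$. Let $Y$ be the set of marked electrons, with their spins recorded. Let $\Psi_Y$ be the normalization of $\prod\cos\vartheta(x_j)\,\Psi(\cdot,Y)$, as a function of the unmarked electrons. Then $|\Psi_Y|^2$ is their conditional law given $Y$. Put $\delta_Y=\delta(\Psi_Y,A)$, and let $\av\cdot$ include the average over the marks. The IMS formula and $T_A\ge0$ give
\begin{equation}\label{remove}
\Bigl\langle\delta_Y+\lambda|Y|+\sum_{\{y,y'\}\subset Y}\frac1{|y-y'|}\Bigr\rangle\le\delta+\int|\nabla\vartheta|^2\rho+\Bigl\langle\sum_{y\in Y}\Phi_{\Psi_Y}(y)\Bigr\rangle .
\end{equation}

Let $\vartheta$ rise linearly in $d$ from $0$ at $d=ab$ to $\pi/2$ at $d=2ab$, where $a\ge C_1$ is a large constant. Put $\Sigma=\sum_{y\in Y}1/d(y)$. If $y$ and $y'$ have the same nearest nucleus, then $|y-y'|\le d(y)+d(y')$. So the repulsion in \eqref{remove} is at least $\frac{ab}{4M}\Sigma^2-\frac14\Sigma$. By \eqref{pot} and $b^{-3}=b(1+\lambda)$,
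\[
\sum_{y\in Y}\Phi_{\Psi_Y}(y)\le C_2\Sigma+\frac{C_2}a\lambda|Y|+\frac12\delta_Y+\frac12C_2^2\,b\Sigma^2 .
\]
Also $\av\Sigma+\int|\nabla\vartheta|^2\rho\le C\sn_b\le C\delta$. We fix $a$ large enough and conclude that
\begin{equation}\label{outer}
\av{\delta_Y}+\lambda\int_{d\ge2ab}\rho\le C\delta .
\end{equation}

\begin{proof}[Proof of \eqref{excess}]
Let $\lambda=0$, so that $b=1$ and $\F=\E^*_\infty$. For a large $R$ choose a pair with $\cF-\F\le1/R$. Then $\delta\le2$ and $\av{\delta_Y}\le C$. Mark the electrons a second time, independently, using
\[
\vartheta_R=\frac\pi2\min\Bigl(1,R^{-1/2}\bigl(\sqrt d-\sqrt{2a}\bigr)_+\Bigr).
\]
Call the new marked set $Y'$. Then $Y'\subset Y$, and given $Y$ the set $Y'$ is independent of the electrons outside $Y$.

Put $h=Rd^{-1}\sin^2\vartheta_R$ and $\Xi=\sum_jh(x_j)$. We have $h\le\pi^2/4$ everywhere, and $h\ge1/4$ where $d\ge8a$ and $\vartheta_R<\pi/2$. Also $R\int|\nabla\vartheta_R|^2\rho\le C\sn_1\le C$.

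Apply \eqref{remove} to $Y'$. In its last term, separate the repulsion due to $Y\setminus Y'$ and move it to the left. What remains is $\av{\sum_{y\in Y'}\Phi_{\Psi_Y}(y)}$. The left side now contains the repulsion of every pair in $Y$ that meets $Y'$. A pair $\{y,y'\}\subset Y$ meets $Y'$ with probability at least
\[
\frac{h(y)d(y)+h(y')d(y')}{2R}.
\]
If $y$ and $y'$ have the same nearest nucleus, this is at least $cR^{-1}h(y)h(y')|y-y'|$. Multiplying by $R$ and using \eqref{pot}, we obtain
\[
R\,\av{\cF(\Psi_{Y'},A)-\F}+c\av{\Xi^2}\le C+C\av{\Xi\,\delta_Y^{1/2}}\le C+C\av{\Xi^2}^{1/2}.
\]
Hence $\av\Xi\le C$ and $\av{\cF(\Psi_{Y'},A)-\F}\le C/R$.

By \eqref{count}, the expected number of electrons in $\Psi_{Y'}$ is at most
\[
\int_{d\le8a}\rho+4\av\Xi\le Z+C_3 .
\]
Let $N_1=\lfloor Z+C_3+1\rfloor$. By Markov's inequality, $\Psi_{Y'}$ has at most $N_1$ electrons with probability at least $(Z+C_3+1)^{-1}$. Therefore
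\[
0\le\E^*_{N_1}-\E^*_\infty\le C(Z+C_3+1)/R .
\]
Letting $R\to\infty$ proves \eqref{excess}.
\end{proof}

\begin{proof}[Proof of \eqref{ions}]
For $0<\lambda\le\lambda_1Z^{4/3}$, let $N(\lambda)$ minimize $\E^*_N+\lambda N$. We claim that
\begin{equation}\label{number}
|N(\lambda)-N^\TF(\lambda)|\le C(1+\lambda)^{2/3}.
\end{equation}
Let $\lambda\ge1$ and take a pair with $N(\lambda)$ electrons and $\delta\le2b^{-19/3}$. The density $\rho^\TF$ is supported in $\{d\le2ab\}$. So \eqref{count} and \eqref{outer} bound the left side of \eqref{number} by
\[
C(b\delta)^{1/2}+C\delta/\lambda\le Cb^{-8/3},
\]
as claimed. For $\lambda\le1$ both numbers are $Z+O(1)$, by monotonicity in $\lambda$, the case $\lambda=1$, Lemma~\ref{tflemma} and \eqref{excess}.

By \eqref{excess}, $\F$ is the minimum of finitely many affine functions, and $\F'=N(\lambda)$ almost everywhere. Integrating \eqref{number} gives
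\begin{equation}\label{grand}
\F(\lambda)-\E^*_\infty=\F^\TF(\lambda)-\cE^\TF_Z+O\bigl((1+\lambda)^{5/3}\bigr).
\end{equation}

If $Z$ is bounded, so are all the energies in \eqref{ions}. Thus we may assume that $Z$ is large. By monotonicity in $N$ it suffices to consider $Z/2\le N<Z$. Put $Q=1+Z-N$ and choose $\lambda$ with $N^\TF(\lambda)=N$. Lemma~\ref{tflemma} gives $1+\lambda\le CQ^{4/3}$. The inequality $\E^*_N\ge\F(\lambda)-\lambda N$ and \eqref{grand} give the lower estimate in \eqref{ions}.

For the upper estimate put $N'=N-C_4Q^{8/9}$, which exceeds $Z/4$ for large $Z$. Choose $\lambda'$ with $N^\TF(\lambda')=N'$. Then $1+\lambda'\le C(C_4Q)^{4/3}$. So for large $C_4$, \eqref{number} shows that $N(\lambda')\le N$. Consequently
\[
\E^*_N\le\E^*_{N(\lambda')}=\F(\lambda')-\lambda'N(\lambda')\le\E^*_\infty+\cE^\TF_{N'}-\cE^\TF_Z+CQ^{20/9}.
\]
Finally, $\cE^\TF_{N'}\le\cE^\TF_N+\lambda'(N-N')\le\cE^\TF_N+CQ^{20/9}$. This completes the proof of Theorem~\ref{main}.
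\end{proof}

\section{Miscellaneous}\label{s6}

\begin{proof}[Proof of Corollary~\ref{cor}]
(i) For $Z\le2$ all the energies are bounded. For $Z>2$ and $N\ge Z$, Lemma~\ref{tflemma} gives $\cE^\TF_{N-1}-\cE^\TF_Z\le C$, and we apply \eqref{ions}.

(ii) By scaling, $n^{-7/3}(\cE^\TF_{Z-n}-\cE^\TF_Z)$ is the first Thomas--Fermi ionization energy of an atom of charge $Z/n$. It has a limit as $Z/n\to\infty$ (see \cite{S2}). Since $20/9<7/3$, the claim follows from \eqref{ions}.

(iii) Take $\lambda=0$ and pass to the Coulomb gauge. By \eqref{ions} we have $\delta\le C$. Theorem~\ref{screen} and \eqref{base2} then give $\cD_{r'}\le C\min(r'^{-6},Z^2)$ for $r'\le1$. Since $\{|x|>r\}\subset\Omega_r$, Lemma~\ref{dipole} gives the bound on the field.

For the bound on the density we may assume that $r$ is small. Choose radial Lipschitz functions $0\le f_\pm\le1$ with
\[
S^*f_-\le\mathbf 1_{\{|x|\le r\}}\le S^*f_+,\qquad\|\nabla f_\pm\|^2\le Cr^{2/3},
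\]
which differ from $\mathbf 1_{\{|x|\le r\}}$ only where $\bigl||x|-r\bigr|\le Cr^{4/3}$. This shell has Thomas--Fermi mass $O(r^{-8/3})$. Moreover,
\[
\Bigl|\int S^*f_\pm\,\bar\nu\Bigr|\le Cr^{1/3}\cD_{r/2}^{1/2}\le Cr^{-8/3}.
\]
It remains to use $\int\rho=\int\rho^\TF=Z$.
\end{proof}

\begin{remark}
The proof does not use the existence or regularity of a minimizing field, nor the value of the magnetic Scott coefficient. With $A=0$ throughout, it is also a proof of the non-magnetic ionization conjecture for a fixed number of nuclei.
\end{remark}

The following questions are not settled here.

\begin{problem}
(i) Prove \eqref{excess} with $Z+CM$, where $C$ does not depend on $M$.

(ii) Prove a positive lower bound, independent of $Z$, for the ionization energy of a neutral atom in the self-generated field.

(iii) Decide whether the excess positive charge of a stable molecule and its inverse bond lengths remain bounded when $\alpha Z$ is fixed. Corollary~\ref{cor}(iii) still allows a magnetic dipole interaction of order $Z$ between two atoms at unit distance.
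\end{problem}

\begin{thebibliography}{EFS3}

\bibitem[EFS2]{EFS2} L.~Erd\H os, S.~Fournais, J.~P.~Solovej, \emph{Second order semiclassics with self-generated magnetic fields}, Ann. Henri Poincar\'e \textbf{13}, 671--730 (2012); arXiv:1105.0512.

\bibitem[EFS3]{EFS3} L.~Erd\H os, S.~Fournais, J.~P.~Solovej, \emph{Scott correction for large atoms and molecules in a self-generated magnetic field}, Commun. Math. Phys. \textbf{312}, 847--882 (2012); arXiv:1105.0521.

\bibitem[ES]{ES} L.~Erd\H os, J.~P.~Solovej, \emph{Ground state energy of large atoms in a self-generated magnetic field}, Commun. Math. Phys. \textbf{294}, 229--249 (2010).

\bibitem[FS]{FS} C.~Fefferman, L.~A.~Seco, \emph{Asymptotic neutrality of large ions}, Commun. Math. Phys. \textbf{128}, 109--130 (1990).

\bibitem[FLL]{FLL} J.~Fr\"ohlich, E.~H.~Lieb, M.~Loss, \emph{Stability of Coulomb systems with magnetic fields. I}, Commun. Math. Phys. \textbf{104}, 251--270 (1986).

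\bibitem[I1]{I1} V.~Ivrii, \emph{Asymptotics of the ground state energy for atoms and molecules in the self-generated magnetic field}, arXiv:1112.5538.

\bibitem[I2]{I2} V.~Ivrii, \emph{Global trace asymptotics in the self-generated magnetic field in the case of Coulomb-like singularities}, arXiv:1112.2487.

\bibitem[I3]{I3} V.~Ivrii, \emph{Asymptotics of the ground state energy of heavy molecules in self-generated magnetic field}, arXiv:1303.4505.

\bibitem[Le]{Le} M.~Lewin, \emph{Geometric methods for nonlinear many-body quantum systems}, J. Funct. Anal. \textbf{260}, 3535--3595 (2011).

\bibitem[L1]{L1} E.~H.~Lieb, \emph{Thomas--Fermi and related theories of atoms and molecules}, Rev. Mod. Phys. \textbf{53}, 603--641 (1981).

\bibitem[L2]{L2} E.~H.~Lieb, \emph{Bound on the maximum negative ionization of atoms and molecules}, Phys. Rev. A \textbf{29}, 3018--3028 (1984).

\bibitem[LLS]{LLS} E.~H.~Lieb, M.~Loss, J.~P.~Solovej, \emph{Stability of matter in magnetic fields}, Phys. Rev. Lett. \textbf{75}, 985--989 (1995).

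\bibitem[LS]{LS} E.~H.~Lieb, B.~Simon, \emph{The Thomas--Fermi theory of atoms, molecules and solids}, Adv. Math. \textbf{23}, 22--116 (1977).

\bibitem[LY]{LY} M.~Loss, H.-T.~Yau, \emph{Stability of Coulomb systems with magnetic fields. III}, Commun. Math. Phys. \textbf{104}, 283--290 (1986).

\bibitem[OA1]{OA1} OpenAI, \emph{Uniform excess charge for Coulomb molecules and the outer radius of neutral atoms}, preprint (2026), github.com/openai/math.

\bibitem[OA2]{OA2} OpenAI, \emph{Generalized ionization energies for full Coulomb atoms} and \emph{Generalized outer-electron radii of neutral Coulomb atoms}, preprints (2026), github.com/openai/math.

\bibitem[SSS]{SSS} L.~A.~Seco, I.~M.~Sigal, J.~P.~Solovej, \emph{Bound on the ionization energy of large atoms}, Commun. Math. Phys. \textbf{131}, 307--315 (1990).

\bibitem[S1]{S1} J.~P.~Solovej, \emph{The ionization conjecture in Hartree--Fock theory}, Ann. of Math. \textbf{158}, 509--576 (2003).

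\bibitem[S2]{S2} J.~P.~Solovej, \emph{A new look at Thomas--Fermi theory}, Mol. Phys. \textbf{114} (2016); arXiv:1601.00497.

\bibitem[SS1]{SS1} J.~P.~Solovej, W.~L.~Spitzer, \emph{A new coherent states approach to semiclassics which gives Scott's correction}, Commun. Math. Phys. \textbf{241}, 383--420 (2003).

\bibitem[SS2]{SS2} J.~P.~Solovej, W.~L.~Spitzer, \emph{New coherent states and a new proof of the Scott correction}, arXiv:math-ph/0210009.

\end{thebibliography}

\end{document}
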